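# Cosmetic crossings and nilpotent quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the crossing circle of a cosmetic generalized crossing change on any knot is trivial in every finite nilpotent quotient of the commutator subgroup of the knot group. We deduce the generalized cosmetic crossing conjecture for every knot with deg Δ = 2g whose Conway polynomial is irreducible in ℤ[z²], or whose minimal genus Seifert surfaces are all free. No L-space hypothesis is needed. Combined with published theorems on incompressible surfaces, this covers all positive knots, and all Montesinos and almost alternating knots with deg Δ = 2g.

## 1. Introduction

Let $L\subset S^3$ be an oriented link. A *crossing disk* $D$ meets $L$ in two points of opposite sign, and $c=\partial D$ is a *crossing circle*. A *generalized crossing change* is $-1/n$ surgery on $c$ with $n\neq0$; the case $n=\pm1$ is an ordinary crossing change. The change is *nugatory* if $c$ bounds a disk in $S^3-L$. It is *cosmetic* if it is not nugatory and the resulting oriented link is isotopic to $L$. Lin's cosmetic crossing conjecture says that knots admit no cosmetic crossing changes. The generalized conjecture says the same for all $n$.

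### Previous results

The conjecture is known for:

- the unknot (Scharlemann–Thompson [ST]), two-bridge knots (Torisu [To]) and fibered knots (Kalfagianni [Ka]);
- genus one knots with $\Delta\ne1$ (Ito [It], extending [BFKP]);
- certain satellites [BK], and crossings whose oriented resolution is a split link (Wang [Wa]).

Lidman and Moore [LM] proved it for knots of square-free determinant whose branched double cover $\Sigma_2$ is an L-space. Boninger [B1] proved it for links that bound a definite Seifert surface and have $\Sigma_2$ an L-space, hence for special alternating knots. In [B2] he gave an Alexander polynomial obstruction, again assuming that $\Sigma_2$ is an L-space.

The strongest result I know of is due to S.-J. Lee [Le]. For any knot, the crossing arc of a cosmetic generalized crossing change lifts to a null-homologous knot in $\Sigma_2$. Consequently the generalized conjecture holds whenever $\Sigma_2$ is an L-space.

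### New results

Let $E$ be the exterior of $L$, let $G=\pi_1E$, and let $\ell:G\to\mathbb Z$ be the total linking number with $L$. Put
$$G_m=\ell^{-1}(m\mathbb Z),\qquad G_\infty=\ker\ell .$$
For a knot, $G_\infty=[G,G]$. Write $\Delta_L$ for the one-variable Alexander polynomial and $\Sigma_m$ for the $m$-fold cyclic branched cover.

**Theorem A.** *Let $L$ be an oriented link with $\Delta_L\neq0$. Let $c\subset E$ be an unknot having linking number zero with each component of $L$. Suppose that for some $n\ne0$, $-1/n$ surgery on $c$ turns $L$ into a link isotopic to $L$. Then:*

1. *For every $m\ge1$, every homomorphism from $G_m$ to a finite nilpotent group kills $c$.*
2. *If $p$ is prime and $\Delta_L\not\equiv0 \pmod p$, every homomorphism from $G_\infty$ to a finite $p$-group kills $c$.*

*In particular, if $L$ is a knot, then $c$ is trivial in every finite nilpotent quotient of $[G,G]$.*

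The linking hypothesis holds for every cosmetic generalized crossing change, because a change between different components alters $\sum_{i<j}\operatorname{lk}(L_i,L_j)$.

The crossing disk lifts to an annulus in $\Sigma_2$ whose core is the lifted crossing arc. So the single homomorphism $G_2\to H_1(\Sigma_2)$ already gives Lee's obstruction to cosmetic crossing changes, and hence the L-space case of the conjecture. The other quotients allow us to dispense with L-spaces.

Call a Seifert surface $S$ *taut* if it has the maximal Euler characteristic $\chi(L)$, and *free* if $\pi_1(S^3-S)$ is free. Say that $L$ has *full degree* if $\Delta_L\ne0$ and its breadth is $1-\chi(L)$. For a knot this means $\deg\Delta=2g$. Equivalently, taut Seifert surfaces are connected and have nonsingular Seifert matrix $V$. In that case $a_L=|\det V|$ is the absolute value of the leading coefficient of $\Delta_L$. The links treated in [B1] have full degree.

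**Theorem B.** *Let $L$ have full degree, and suppose that its taut Seifert surfaces are all free. Then $L$ admits no cosmetic generalized crossing change. More generally, it suffices that for each taut $S$ the group $\pi_1(S^3-S)$ is residually a finite $p$-group for some prime $p\nmid a_L$.*

**Theorem C.** *Let $K$ be a knot of full degree that admits a cosmetic generalized crossing change. Then its Conway polynomial factors as $\nabla_K=\nabla_{K_1}\nabla_{K_2}$, where $K_1,K_2$ are knots with nonconstant Conway polynomials. Hence the generalized conjecture holds for every knot of full degree whose Conway polynomial is irreducible in the ring $\mathbb Z[z^2]$. In particular, it holds when $\Delta_K$ is irreducible of degree $2g(K)$.*

Theorem B contains Kalfagianni's theorem on fibered knots. The genus one case of Theorem C is Ito's theorem.

**Corollary D.** *The following knots admit no cosmetic generalized crossing change:*

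- (a) *knots of full degree with no closed essential surface in their exterior;*
- (b) *algebraically alternating or toroidally alternating knots of full degree, including all alternating knots, and all Montesinos and almost alternating knots of full degree;*
- (c) *all positive knots.*

Parts (b) and (c) use theorems of Adams and Ozawa, quoted without proof in Section 5. Theorems A–C do not depend on them. Special alternating knots are, up to mirroring, both alternating and positive, so (b) and (c) each extend the theorem of [B1] on those knots.

**Examples.** Consider the pretzel knot $P(p_1,\dots,p_{2g+1})$ with all $p_i$ odd and $|p_i|\ge3$. Its standard genus $g$ Seifert surface has
$$|\det V|=2^{-(2g+1)}\Big|\prod(p_i+1)-\prod(p_i-1)\Big| .$$
Corollary D(b) applies whenever this is nonzero. If at least two $p_i$ are positive and at least two are negative, then $\Sigma_2$ has a horizontal foliation [EHN], so it is not an L-space [OS]. If also $|\det V|>1$, the knot is non-fibered of genus at least two, and lies outside the classes listed above. For instance, $P(3,3,3,-3,-3)$ has $|\det V|=4$.

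We do not prove the full conjecture. Theorem A gives no information about knots with $\Delta=1$.

**Method.** The idea of summing correction terms over spin$^c$ structures that restrict bijectively to both ends of a cobordism is in [Le]. We apply it inductively along a tower of nonabelian branched covers, whose first Betti numbers may be positive and in which the linking numbers of the lifts of $c$ are unknown. A signature argument supplies definiteness. Summing only over deck-invariant spin$^c$ structures removes the unknown linking numbers.

## 2. Quoted results

For a prime $p$, write the lower $p$-central series of a group $H$ as
$$\Phi_1H=H,\qquad \Phi_{k+1}H=[H,\Phi_kH]\,(\Phi_kH)^p .$$
Every homomorphism from $H$ to a finite $p$-group kills some $\Phi_kH$. If $H_1(H;\mathbb F_p)$ is finite, then each $H/\Phi_kH$ is a finite $p$-group.

**Behrens–Golla** [BG, Theorem 4.1]. Let $Y$ be a closed connected oriented 3-manifold with a torsion spin$^c$ structure $\mathfrak t$. The twisted correction term $\underline d$ gives an invariant $\delta(Y,\mathfrak t)=4\underline d(Y,\mathfrak t)+2b_1(Y)\in\mathbb Q$. Suppose $(W,\mathfrak s)$ is a negative semidefinite spin$^c$ cobordism from $(Y,\mathfrak t)$ to $(Y',\mathfrak t')$, with $\mathfrak t,\mathfrak t'$ torsion and $H_1(Y;\mathbb Q)\to H_1(W;\mathbb Q)$ injective. Then
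$$c_1(\mathfrak s)^2+b_2^-(W)\le\delta(Y',\mathfrak t')-\delta(Y,\mathfrak t).\tag{1}$$

**Gabai** [Ga, Corollary 2.4]. Let $M$ be a Haken 3-manifold bounded by tori, and let $S$ be a Thurston norm minimizing surface disjoint from a boundary torus $T$. Then $S$ remains norm minimizing in all but at most one Dehn filling of $T$.

**Stallings** [St]. A map of connected complexes that is an isomorphism on $H_1(\,\cdot\,;\mathbb F_p)$ and onto on $H_2(\,\cdot\,;\mathbb F_p)$ induces isomorphisms on $\pi_1/\Phi_k\pi_1$ for all $k$.

## 3. A tower of branched covers

In this section and the next, $L$, $c$ and $n$ are as in Theorem A, and $L'$ is the link obtained by the surgery. After a reflection we may assume $n>0$. Let $\lambda$ be the zero-framed longitude of $c$.

Attach $n$ two-handles with framing $-1$ to $S^3\times I$ along parallel copies of $\lambda$. This gives a cobordism $W$ from $(S^3,L)$ to $(S^3,L')$ that contains $L\times I$ and has $\sigma(W)=-n$.

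Give each component of the tubular neighborhood $\nu L$ coordinates $S^1\times D^2$, using its orientation and Seifert framing. The surgery preserves these framings, since $\operatorname{lk}(c,L_i)=0$. We may therefore fix an orientation-preserving diffeomorphism
$$\varphi:(S^3,L)\to(S^3,L')$$
between the ends of $W$ that permutes these solid tori and is the identity in their coordinates.

Call $m$ *admissible* if every lift of $\lambda$ to $\Sigma_m$ is rationally null-homologous in the complement of the preimage of $c$.

**Proposition 1.** *If $m$ is admissible, then $c\in\Phi_kG_m$ for every prime $p$ and every $k$.*

*Proof.* We use induction on $k$, the case $k=1$ being clear. Assume $c\in\Phi_kG_m$.

**Step 1: the covering cobordism.** Let $G'$ be the group of $L'$, and let $\Pi=\pi_1(W-L\times I)$. Both $G\to\Pi$ and $G'\to\Pi$ are onto, and the kernel of the first is normally generated by $c$. The map $\ell$ descends to $\Pi$ and pulls back to the total linking number on $G'$.

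For $\Gamma\in\{G,G',\Pi\}$, put $N_j(\Gamma)=\Phi_j(\ell^{-1}(m\mathbb Z))$. This is a normal subgroup of finite index in $\Gamma$. The two surjections carry $N_j(G)$ and $N_j(G')$ onto $N_j(\Pi)$. Set
$$Q=\Pi/N_k(\Pi),\qquad P=N_1(\Pi)/N_k(\Pi),\qquad q=|Q|=m|P| .$$
By the induction hypothesis, $G/N_k(G)\to Q$ is an isomorphism. Since $\varphi_*N_k(G)=N_k(G')$, the surjection $G'/N_k(G')\to Q$ is between groups of equal finite order. It is therefore an isomorphism too.

Let $\widetilde W\to W$ be the $Q$-cover branched along $L\times I$. Its ends $Y$ and $Y'$ are the connected branched covers associated with $N_k(G)$ and $N_k(G')$. Thus $\varphi$ lifts to an orientation-preserving diffeomorphism $\tilde\varphi:Y\to Y'$. Because $\varphi_*N_1(G)=N_1(G')$, this lift intertwines the two $P$-actions, up to an automorphism of $P$.

The cobordism $\widetilde W$ consists of $qn$ two-handles, freely permuted by $Q$.

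**Step 2: definiteness.** We claim that $\sigma(\widetilde W)=-qn$.

Glue the ends of $W$ by $\varphi$ and the ends of $\widetilde W$ by $\tilde\varphi$. This gives a $q$-fold branched cover of closed oriented 4-manifolds, branched along tori with trivial normal bundles. Remove tubular neighborhoods of the tori and of their preimages. What remains is an unbranched cover $\widetilde Z\to Z$ of manifolds bounded by 3-tori. By Novikov additivity, $\sigma(Z)=\sigma(W)$ and $\sigma(\widetilde Z)=\sigma(\widetilde W)$.

The involution $-I$ of $\mathbb R^3/\mathbb Z^3$ reverses orientation and lifts to every connected finite cover. Use it and its lifts to glue two identically oriented copies of $\widetilde Z\to Z$ along their boundaries. The signature is multiplicative in unbranched covers of closed manifolds, so $2\sigma(\widetilde Z)=2q\,\sigma(Z)$. This proves the claim.

The image of $H_2(Y;\mathbb Q)$ lies in the radical of the intersection form of $\widetilde W$. The quotient of $H_2(\widetilde W;\mathbb Q)$ by this image is the kernel of the attaching map
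$$H_2(\widetilde W,Y;\mathbb Q)=\mathbb Q^{qn}\to H_1(Y;\mathbb Q).$$
Since the signature is $-qn$, this map is zero, and $\widetilde W$ is negative semidefinite with $b_2^-=qn$. In particular, all attaching circles are torsion in $H_1(Y)$, and $H_1(Y;\mathbb Q)\to H_1(\widetilde W;\mathbb Q)$ is injective. The same argument applies to the dual handles attached to $Y'$. We obtain an exact sequence
$$0\to H^2(\widetilde W,Y;\mathbb Z)\to H^2(\widetilde W;\mathbb Z)\to H^2(Y;\mathbb Z)\to0,\tag{2}$$
and the same sequence with $Y'$ in place of $Y$.

**Step 3: invariant classes.** Let $\pi:\widetilde W\to W_m=\widetilde W/P$ be the quotient map. Then $W_m$ is a cobordism from $\Sigma_m$ to $\Sigma_m'=\Sigma_m(L')$ with $b=mn$ two-handles.

By admissibility, their attaching circles are rationally null-homologous, with rational linking matrix $-I$. Capping off the cores gives classes $h_1,\dots,h_b\in H_2(W_m;\mathbb Q)$ with $h_i\cdot h_j=-\delta_{ij}$. Together with $H_2(\Sigma_m;\mathbb Q)$, they span $H_2(W_m;\mathbb Q)$.

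Let $e_i\in H^2(W_m;\mathbb Q)$ be Poincaré dual to the $i$th cocore. It vanishes on $H_2(\Sigma_m;\mathbb Q)$ and satisfies $e_i(h_j)=\delta_{ij}$. Evaluating on the same classes shows that the Poincaré dual of the $i$th core is $-e_i$. Hence $e_i\cdot e_j=-\delta_{ij}$. Moreover, the two groups
$$H^2(W_m,\Sigma_m;\mathbb Z)\quad\text{and}\quad H^2(W_m,\Sigma'_m;\mathbb Z)$$
map isomorphically onto the *same* lattice $\bigoplus\mathbb Ze_i\subset H^2(W_m;\mathbb Q)$.

Now let $\mathfrak s$ be a $P$-invariant spin$^c$ structure on $\widetilde W$. Here and below, invariance refers to the isomorphism class. By transfer, its rational first Chern class is pulled back from $W_m$. The following are therefore equivalent:

- $\mathfrak s|_Y$ is torsion;
- $\mathfrak s|_{Y'}$ is torsion;
- rationally, $c_1(\mathfrak s)=\sum_i x_i(\mathfrak s)\,\pi^*e_i$ for some $x(\mathfrak s)\in\mathbb Q^b$.

Let $\mathcal S$ be the set of $P$-invariant structures satisfying these conditions. For $\mathfrak s\in\mathcal S$,
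$$c_1(\mathfrak s)^2+b_2^-(\widetilde W)=|P|\sum_{i=1}^b\big(1-x_i(\mathfrak s)^2\big).\tag{3}$$

**Step 4: summing correction terms.** Let $\mathcal T$ and $\mathcal T'$ be the finite sets of $P$-invariant torsion spin$^c$ structures on $Y$ and $Y'$. The map $\tilde\varphi$ gives a bijection between them that preserves $\delta$.

These sets are nonempty. To see this, extend the vector field $\partial_\theta$ along the $S^1$ factors of $\nu L$ to a nowhere zero vector field on $S^3$. This is possible because $TS^3$ is trivial and every map $\nu L\to S^2$ is null-homotopic. The field lifts to a nowhere zero $Q$-invariant field on $Y$. The associated spin$^c$ structure is $Q$-invariant, and it is torsion because $H^2(Y;\mathbb Q)^Q\cong H^2(S^3;\mathbb Q)=0$.

Put
$$\mathcal S_0=\{\mathfrak s\in\mathcal S: x(\mathfrak s)\in(-1,1]^b\}.$$
We claim that restriction gives bijections $\mathcal S_0\to\mathcal T$ and $\mathcal S_0\to\mathcal T'$.

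Let $\mathfrak t\in\mathcal T$. By (2), its extensions to $\widetilde W$ form a torsor over $H^2(\widetilde W,Y;\mathbb Z)\cong\mathbb Z[P]^b$, with a compatible $P$-action. Since $H^1(P;\mathbb Z[P]^b)=0$, there is an invariant extension. The invariant extensions form a torsor over
$$H^2(\widetilde W,Y;\mathbb Z)^P=\pi^*H^2(W_m,\Sigma_m;\mathbb Z).$$
By Step 3, $x$ maps them bijectively onto a coset of $2\mathbb Z^b$. Exactly one of them lies in $\mathcal S_0$. The argument for $Y'$ is identical, and the claim follows.

Sum (1) over $\mathcal S_0$ and use (3):
$$|P|\sum_{\mathfrak s\in\mathcal S_0}\sum_i\big(1-x_i(\mathfrak s)^2\big)\le\sum_{\mathfrak t'\in\mathcal T'}\delta(Y',\mathfrak t')-\sum_{\mathfrak t\in\mathcal T}\delta(Y,\mathfrak t)=0 .$$
Each term on the left is nonnegative. Hence $x(\mathfrak s)=(1,\dots,1)$ for all $\mathfrak s\in\mathcal S_0$, and any two members of $\mathcal S_0$ differ by a torsion class.

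If $u\in H^2(Y;\mathbb Z)$ is a $P$-invariant torsion class and $\mathfrak t\in\mathcal T$, then $\mathfrak t+u\in\mathcal T$. Comparing their extensions in $\mathcal S_0$ gives:

$(*)$ *Every $P$-invariant torsion class in $H^2(Y;\mathbb Z)$ is the restriction of a torsion class on $\widetilde W$.*

**Step 5: invariant characters kill $c$.** Let $\psi\in H^1(Y;\mathbb Q/\mathbb Z)$ be $P$-invariant. Let $\beta$ be the Bockstein of $0\to\mathbb Z\to\mathbb Q\to\mathbb Q/\mathbb Z\to0$. Its image is the torsion subgroup of $H^2(\,\cdot\,;\mathbb Z)$.

By $(*)$, there is $\psi'\in H^1(\widetilde W;\mathbb Q/\mathbb Z)$ with $\beta(\psi-\psi'|_Y)=0$. So $\psi-\psi'|_Y$ lifts to a rational class. It therefore vanishes on the attaching circles, which are torsion by Step 2. The class $\psi'$ also vanishes on them, since they bound disks in $\widetilde W$. Thus $\psi$ vanishes on every lift of $c$.

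Suppose now that $c\notin N_{k+1}(G)$. Choose a homomorphism
$$\psi_0:N_k(G)\to N_k(G)/N_{k+1}(G)\to\mathbb Q/\mathbb Z$$
with $\psi_0(c)\ne0$. It is invariant under conjugation by $N_1(G)$. We modify it so that it descends to the branched cover.

Let $\mu_i$ be a meridian of $L_i$, and let $r_i$ be its order in $Q$. Choose $\theta_i\in\mathbb Q/\mathbb Z$ with $r_i\theta_i=\psi_0(\mu_i^{r_i})$, and put
$$\psi=\psi_0-\sum_i\theta_i\operatorname{lk}(\,\cdot\,,L_i).$$
Then $\psi$ is $N_1(G)$-invariant and kills each $\mu_i^{r_i}$. Since $G=N_1(G)\langle\mu_i\rangle$, it kills all $G$-conjugates of these elements. These conjugates generate the kernel of $N_k(G)\to\pi_1Y$. So $\psi$ defines a $P$-invariant class in $H^1(Y;\mathbb Q/\mathbb Z)$ with $\psi(c)=\psi_0(c)\neq0$, a contradiction. ∎

## 4. Proof of Theorem A

We must show that every $m$ is admissible. This takes some care when $\Delta_L$ vanishes at a root of unity.

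Let $\Lambda=\mathbb Z[t^{\pm1}]$, and let $E_\infty$ be the infinite cyclic cover of $E$ with group $G_\infty$. Put $A=H_1(E_\infty)$. Let $B$ be the first homology of the complement in $E_\infty$ of all lifts of $c$. Let $J\subset\Lambda$ be the annihilator of the class $[\tilde c]\in A$ of a lift of $c$.

**Lemma 2.** *The ideal $J$ annihilates the class in $B$ of each lift of $\lambda$.*

*Proof.* Choose a connected Seifert surface $S$ disjoint from $c$. Fix a basis of $H_1(S)\cong\mathbb Z^r$. Let $V$ be the Seifert matrix, let $v\in\mathbb Z^r$ be the vector of linking numbers of the basis with $c$, and put $R=V-tV^T$.

Linking numbers with the basis and with $c$ identify $H_1(S^3-(S\cup c))$ with $\mathbb Z^r\oplus\mathbb Z$. The two push-offs of $y\in H_1(S)$ are $(Vy,v^Ty)$ and $(V^Ty,v^Ty)$, and $\lambda=(v,0)$. The Mayer–Vietoris sequence gives
$$A=\Lambda^r/R\Lambda^r,\qquad B=(\Lambda^r\oplus\Lambda)\big/\{(Ry,\,(1-t)v^Ty):y\in\Lambda^r\},$$
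with $[\tilde c]$ represented by $v$.

After the surgery, $S$ is a Seifert surface for $L'$ with Seifert matrix $V+nvv^T$. The Conway-normalized Alexander polynomials of $L$ and $L'$ agree, so
$$\det R=\det\big(R+n(1-t)vv^T\big)=\det R\cdot\big(1+n(1-t)\,v^TR^{-1}v\big).$$
As $\det R\ne0$, we get $v^TR^{-1}v=0$ in $\mathbb Q(t)$.

If $f\in J$, then $fv=Ry$ for some $y\in\Lambda^r$, and $v^Ty=f\,v^TR^{-1}v=0$. Hence $f\cdot(v,0)=(Ry,(1-t)v^Ty)$ is zero in $B$. ∎

**Lemma 3.** *Every $m\ge1$ is admissible.*

*Proof.* Call a root of unity $\omega\neq1$ *good* if $f(\omega)\ne0$ for some $f\in J$.

First suppose that all $m$th roots of unity other than $1$ are good. Decompose the complex first homology of $\Sigma_m$ minus the preimage of $c$ into eigenspaces of the deck transformation. By Lemma 2, a lift of $\lambda$ has zero component in the $\omega$-eigenspace for each $\omega\ne1$. The $1$-eigenspace projects isomorphically onto $H_1(S^3-c;\mathbb C)$, where $\lambda=0$. So $m$ is admissible.

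We now show that every root of unity $\omega\ne1$ is good, by induction on its order $d$. Choose a prime $p\mid d$ and write $d=p^sm$ with $p\nmid m$. Since $m<d$, the induction hypothesis and the previous paragraph show that $m$ is admissible. By Proposition 1, $c$ dies in every finite $p$-group quotient of $G_m$.

Choose a maximal ideal of $\mathbb Z[\omega]$ containing $p$, and let $\mathfrak m\subset\Lambda$ be its preimage under $t\mapsto\omega$. Then $\Lambda/\mathfrak m$ is a finite field of characteristic $p$. Since $\omega^m$ has $p$-power order, $t^m-1\in\mathfrak m$.

For each $j$, the module $A/\mathfrak m^jA$ is thus a finite $p$-group on which $t^m$ acts unipotently, hence with some order $p^e$. Let $\mu$ be a meridian. The group $G_m=G_\infty\rtimes\langle\mu^m\rangle$ maps onto the finite $p$-group
$$(A/\mathfrak m^jA)\rtimes\mathbb Z/p^e .$$
It follows that $[\tilde c]\in\bigcap_j\mathfrak m^jA$. By Krull's intersection theorem, some $f\in1+\mathfrak m$ annihilates $[\tilde c]$. Then $f\in J$ and $f(\omega)\neq0$. ∎

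*Proof of Theorem A.* A finite nilpotent group is a product of $p$-groups, so part 1 follows from Proposition 1 and Lemma 3.

For part 2, the hypothesis makes $H_1(G_\infty;\mathbb F_p)=A/pA$ finite. So $F=G_\infty/\Phi_kG_\infty$ is a finite $p$-group for each $k$. Conjugation by $\mu$ acts on $F$ with some finite order $m$. The quotient map $G_\infty\to F$ then extends to $G_m$ by sending $\mu^m$ to $1$. By part 1, $c\in\Phi_kG_\infty$, and this holds for all $k$.

For a knot, $\Delta(1)=\pm1$, so part 2 applies to every prime. ∎

## 5. Proofs of Theorems B and C and Corollary D

For a Seifert surface $S$, let $X_S$ be the exterior of $S$ in $S^3$. The next lemma is the standard argument of [ST]; see also [BFKP] and [B1].

**Lemma 4.** *Suppose $\Delta_L\ne0$ and $c=\partial D$ gives a cosmetic generalized crossing change. After shrinking $D$, there is a taut Seifert surface $S$ that is disjoint from $c$ and meets $D$ in a single arc $\gamma$. Moreover, $c\neq1$ in $\pi_1X_S$.*

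*Proof.* Since $\Delta_L\ne0$, the link is non-split and all its Seifert surfaces are connected. The exterior $M$ of $L\cup c$ is irreducible: a reducing sphere would separate the unknot $c$ from $L$, making the change nugatory.

Choose $S$ with maximal Euler characteristic among Seifert surfaces disjoint from $c$. It is incompressible and norm minimizing in $M$. By Gabai's theorem, it is taut for at least one of $L$ and $L'$. Since $\chi(L)=\chi(L')$, it is taut for both.

The intersection $S\cap D$ consists of an arc $\gamma$ and some circles. Circles bounding disks in $D-\gamma$ can be removed by incompressibility and irreducibility. The remaining circles are parallel to $c$, and we remove them by shrinking $D$.

Now $c$ is isotopic in $X_S$ to the simple closed curve $D\cap\partial X_S$. If it were null-homotopic in $X_S$, Dehn's lemma would make the change nugatory. ∎

**Lemma 5.** *In the situation of Lemma 4, suppose that $L$ has full degree and that $p\nmid a_L$ is prime. Then every homomorphism from $\pi_1X_S$ to a finite $p$-group kills $c$.*

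*Proof.* The push-offs $i_\pm:S\to X_S$ induce $V$ and $V^T$ on first homology. Both spaces have no homology above degree one, by Alexander duality in the case of $X_S$. Since $p\nmid\det V$, both push-offs are $\mathbb F_p$-homology equivalences.

The space $E_\infty$ is a bi-infinite chain of copies of $X_S$ glued along copies of $S$. By Mayer–Vietoris and passage to the direct limit, $X_S\to E_\infty$ is an $\mathbb F_p$-homology equivalence. Stallings' theorem gives
$$\pi_1X_S/\Phi_k\pi_1X_S\cong G_\infty/\Phi_kG_\infty\quad\text{for all }k.$$
Since $\Delta_L\not\equiv0\pmod p$, Theorem A(2) applies and finishes the proof. ∎

*Proof of Theorem B.* Suppose there is a cosmetic generalized crossing change. By Lemmas 4 and 5, for some taut $S$ the group $\pi_1X_S$ contains a nontrivial element that dies in every finite $p$-group quotient, for every $p\nmid a_L$. This contradicts the residual hypothesis. Free groups are residually finite $p$-groups for every $p$, so the first statement follows as well. ∎

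*Proof of Theorem C.* Take $S$ and $\gamma$ from Lemma 4, and write $X=X_S$.

By Lemma 5, $c$ vanishes in $H_1(X;\mathbb F_p)$ for all $p\nmid a_K$. The linking number of $c$ with a curve on $S$ is, up to sign, the intersection number of that curve with $\gamma$. So no curve on $S$ crosses $\gamma$ exactly once, and $\gamma$ separates $S$ into surfaces $S_1$ and $S_2$. Neither is a disk, since $c\neq1$ in $\pi_1X$. Let $g_i>0$ be the genus of $S_i$, and put $K_i=\partial S_i$.

View $\partial X$ as two copies of $S$ joined along $K$, and take an endpoint of $\gamma$ as base point. Write
$$w=[\partial S_1]=\prod_{j=1}^{g_1}[a_j,b_j]$$
for standard generators of $\pi_1S_1$. The curve $c$ is isotopic to the union of the two push-offs of $\gamma$. Up to conjugacy and inversion, therefore,
$$c=i_+(w)\,i_-(w)^{-1}.$$
Put
$$\Omega_\pm=\sum_j i_\pm(a_j)\wedge i_\pm(b_j)\in{\textstyle\bigwedge^2}H_1(X;\mathbb Z).$$

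Let $p\nmid a_K$ and $\xi,\eta\in H^1(X;\mathbb F_p)$. Since $H^2(X;\mathbb F_p)=0$, the map $(\xi,\eta):\pi_1X\to\mathbb F_p^2$ lifts to the Heisenberg group of order $p^3$. The lift sends $i_\pm(w)$ to the central element $(\xi\wedge\eta)(\Omega_\pm)$. By Lemma 5 it kills $c$. As $\xi$ and $\eta$ are arbitrary, $\Omega_+\equiv\Omega_-\pmod p$. This holds for infinitely many $p$, and $H_1(X;\mathbb Z)$ is free, so $\Omega_+=\Omega_-$.

The maps $i_\pm$ are injective on rational homology. Hence the contractions of $\Omega_\pm$ with elements of $H^1(X;\mathbb Q)$ form exactly the subspace $i_\pm H_1(S_1;\mathbb Q)$. We conclude that
$$U:=i_+H_1(S_1;\mathbb Q)=i_-H_1(S_1;\mathbb Q),\qquad\dim U=2g_1 .$$

For $y,y'\in H_1(S)$ we have $\operatorname{lk}((i_+-i_-)y,\,y')=\pm\,y\cdot y'$. The intersection form of $S_1$ is nondegenerate, so $i_+-i_-$ maps $H_1(S_1;\mathbb Q)$ injectively into $U$, and hence onto $U$. The same formula then shows that $U$ has zero linking with $H_1(S_2)$.

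Thus both push-offs of $H_1(S_1)$ have zero linking with $H_1(S_2)$, and $V=V_1\oplus V_2$ with $V_i$ a Seifert matrix of $S_i$. It follows that $\nabla_K=\nabla_{K_1}\nabla_{K_2}$. Since $\det V_i\neq0$, we have $\deg\nabla_{K_i}=2g_i>0$. ∎

*Proof of Corollary D.* Consider the following property of a knot $K$:

$(\dagger)$ *Every closed incompressible surface in the exterior of $K$ contains a loop having nonzero linking number with $K$.*

This property implies that every taut Seifert surface $S$ is free. Indeed, $X_S$ is irreducible and has connected boundary. If it is not a handlebody, then maximally compressing its boundary produces a closed incompressible surface $F\subset X_S$ of positive genus. Since $S$ is incompressible, $F$ is incompressible in $E$. But $F$ misses $S$, so all its loops have linking number zero with $K$.

By Theorem B, it remains to check $(\dagger)$ and full degree in each case.

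(a) Every closed incompressible surface is a boundary-parallel torus, and so contains a meridian.

(b) Every closed incompressible surface in the complement of an algebraically alternating knot is meridionally compressible, by Ozawa [Oz2]. The same holds for toroidally alternating knots, by Adams [Ad]. The boundary of a meridional compressing disk has linking number $\pm1$ with $K$, which gives $(\dagger)$. These classes contain the alternating, almost alternating and Montesinos knots. Alternating knots have full degree by the Crowell–Murasugi theorem.

(c) Property $(\dagger)$ for positive knots is Ozawa's theorem [Oz1, Theorem 1.1]. Positive knots are homogeneous, and so have full degree by Cromwell [Cr]. ∎

## References

- [Ad] C. Adams, *Toroidally alternating knots and links*, Topology 33 (1994).
- [BFKP] C. Balm, S. Friedl, E. Kalfagianni, M. Powell, *Cosmetic crossings and Seifert matrices*, Comm. Anal. Geom. 20 (2012).
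- [BK] C. Balm, E. Kalfagianni, *Knots without cosmetic crossings*, arXiv:1406.1755.
- [BG] S. Behrens, M. Golla, *Heegaard Floer correction terms, with a twist*, Quantum Topol. 9 (2018); arXiv:1505.07401.
- [B1] J. Boninger, *On the cosmetic crossing conjecture for special alternating links*, arXiv:2302.12236.
- [B2] J. Boninger, *An Alexander polynomial obstruction to cosmetic crossing changes*, arXiv:2407.12763.
- [Cr] P. Cromwell, *Homogeneous links*, J. London Math. Soc. 39 (1989).
- [EHN] D. Eisenbud, U. Hirsch, W. Neumann, *Transverse foliations of Seifert bundles and self homeomorphism of the circle*, Comment. Math. Helv. 56 (1981).
- [Ga] D. Gabai, *Foliations and the topology of 3-manifolds II*, J. Differential Geom. 26 (1987).
- [It] T. Ito, *Cosmetic crossing conjecture for genus one knots with non-trivial Alexander polynomial*, arXiv:2102.09116.
- [Ka] E. Kalfagianni, *Cosmetic crossing changes of fibered knots*, J. Reine Angew. Math. 669 (2012).
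- [Le] S.-J. Lee, *Cosmetic crossings and the knot complement problem*, arXiv:2611.24532.
- [LM] T. Lidman, A. Moore, *Cosmetic surgery in L-spaces and nugatory crossings*, Trans. Amer. Math. Soc. 369 (2017).
- [Oz1] M. Ozawa, *Closed incompressible surfaces in the complements of positive knots*, Comment. Math. Helv. 77 (2002); arXiv:math/0104219.
- [Oz2] M. Ozawa, *Rational structure on algebraic tangles and closed incompressible surfaces in the complements of algebraically alternating knots and links*, Topology Appl. 157 (2010); arXiv:0803.1302.
- [OS] P. Ozsváth, Z. Szabó, *Holomorphic disks and genus bounds*, Geom. Topol. 8 (2004).
- [ST] M. Scharlemann, A. Thompson, *Link genus and the Conway moves*, Comment. Math. Helv. 64 (1989).
- [St] J. Stallings, *Homology and central series of groups*, J. Algebra 2 (1965).
- [To] I. Torisu, *On nugatory crossings for knots*, Topology Appl. 92 (1999).
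- [Wa] J. Wang, *The cosmetic crossing conjecture for split links*, arXiv:2006.01070.
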